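\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1.15in]{geometry}
\newcommand{\rth}{\mathbb{R}^3}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ve}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Properness and area growth of constant mean curvature\\ surfaces of finite genus in $\mathbb R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a local area estimate for surfaces embedded in $\rth$ with nonzero constant mean curvature, which depends only on the genus. It implies that every complete such surface of finite genus is proper and has at most cubic area growth, whatever its set of ends. This proves a conjecture of Meeks and Tinaglia when the mean curvature is not zero.

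\vspace{.3cm}
\noindent{\it Mathematics Subject Classification:} Primary 53A10, Secondary 49Q05, 53C42

\noindent{\it Key words and phrases:} Constant mean curvature, area estimates, finite genus, Calabi--Yau problem.
\end{abstract}

\section{Introduction.}

A basic question about complete embedded surfaces of constant mean curvature in $\rth$ is which topological hypotheses force them to be proper. For minimal surfaces, Colding and Minicozzi~\cite{CM} showed that finite topology suffices, and Meeks, P\'erez and Ros~\cite{MPR} extended this to finite genus and countably many ends. For nonzero mean curvature, Meeks and Tinaglia~\cite{MT} proved that the simply-connected examples are round spheres and, more generally, that finite topology implies properness. They conjectured that finite genus alone implies properness and at most cubic area growth~\cite[Conjecture~3.8]{MT}. We prove this for nonzero mean curvature.

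\begin{theorem}\label{proper}
A complete surface of finite genus with compact (possibly empty) boundary, embedded in $\rth$ with nonzero constant mean curvature, is properly embedded. Its area in any ball of radius $R\geq1$ is at most $CR^3$, where $C$ depends on the surface.
\end{theorem}

No assumption is made on the ends, which a priori may form a Cantor set.

In this paper an {\em $H$-surface} is an oriented, injectively immersed surface in $\rth$ with constant mean curvature $H>0$. It may have boundary and it may be disconnected; its genus is the sum of the genera of its components. We write $\B(z,R)$ for an open ball of $\rth$.

The results of~\cite{MT} rest on radius and curvature estimates for disks. Unduloids with small necks show that neither estimate holds for annuli. Theorem~\ref{proper} comes instead from an estimate of the area.

\begin{theorem}[Area Estimates]\label{area}
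Given $g\geq0$ and $\ve>0$, there is a constant $C(g,\ve)$ such that for every compact $H$-surface $M$ of genus at most $g$ and every $z\in\rth$,
\[
\mathrm{Area}\Big\{p\in M\cap\B(z,1/H)\ \Big|\ d_M(p,\partial M)\geq \frac{\pi/2+\ve}{H}\Big\}\leq \frac{C(g,\ve)}{H^2}.
\]
\end{theorem}

The distance here is intrinsic, so $\partial M$ may pass through the ball. The number $\pi/2$ cannot be lowered, as one sees from a union of many nearby vertical translates of a spherical cap slightly smaller than a hemisphere.

Since the estimate is local, it characterizes properness.

\begin{corollary}\label{iff}
A complete $H$-surface without boundary is properly embedded if and only if its intersection with every ball of $\rth$ has finite genus.
\end{corollary}

For complete surfaces the dependence on the genus can be made explicit.

\begin{theorem}\label{growth}
There is an absolute constant $C$ such that every complete connected $H$-surface $M$ of genus $g<\infty$ without boundary satisfies
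\[
\mathrm{Area}(M\cap\B(z,R))\leq C\Big(HR^3+\sqrt{gR^3/H}\Big)\qquad\text{for all $z\in\rth$ and $R\geq1/H$.}
\]
\end{theorem}

Earlier area estimates assume a curvature bound~\cite{MTreg} or concern closed surfaces in flat 3-tori~\cite{MTtori}. Recently Niu~\cite{Niu} bounded the area weighted by the inscribed radius, for hypersurfaces that are assumed to be proper. Our proofs use neither Colding--Minicozzi theory nor its extension to $H$-disks in~\cite{MTcurv,MT}. Thus Theorem~\ref{proper}, combined with Meeks' theorem that a properly embedded $H$-surface of finite topology cannot have exactly one end~\cite{Me}, also gives a new proof of the main theorem of~\cite{MT}. We do not settle the minimal case of the conjecture; see Remark~\ref{minimal}.

The idea is to study a typical point of a region with very large area. By Gauss--Bonnet, such a point lies on an almost flat sheet, and it has neighboring sheets very close by on both sides. Oppositely oriented neighbors enclose a definite volume because $H>0$, so they are rare. On the other hand, a sheet lying between two neighbors with its own orientation is trapped between stable surfaces, and so it cannot develop high curvature. Hence the highly curved part of the surface has controlled area. Sections~\ref{sec:scale} and~\ref{sec:stacks} prepare this argument, Section~\ref{sec:area} proves Theorem~\ref{area}, and Section~\ref{sec:proper} contains the applications.

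Several tools are adapted from earlier work. Lemma~\ref{curved} contains an intrinsic version of Ilmanen's local Gauss--Bonnet estimate~\cite{Il}. The stability of nearby disjoint sheets, and the plan of comparing intrinsic and extrinsic distances at a smallest bad scale, come from~\cite{CM2,CM}. The barriers of Lemma~\ref{barrier} are those of Ros and Rosenberg~\cite{RR}, and Lemma~\ref{slab} is a simple case of White's control of area blow-up~\cite{Wh}.

\section{The Curvature Scale.}\label{sec:scale}

In Sections~\ref{sec:scale}--\ref{sec:area}, $M$ is a compact $H$-surface of genus at most $g$. Its unit normal $\nu$ satisfies $\Delta_MX=2H\nu$, where $X$ is the position vector. Its second fundamental form and Gauss curvature satisfy $|A|^2=4H^2-2K_M$. We use the following notation.
\begin{itemize}
\item $d$ is the intrinsic distance and $b(p)=d(p,\partial M)$.
\item $B(p,t)$ is an open intrinsic ball and $N_t(U)=\{p\mid d(p,U)\leq t\}$.
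\item $|U|$ is the area of $U$, and $D(t)\subset\mathbb R^2$ is the open disk of radius $t$ about the origin.
\item A {\em $t$-net} of a set is a maximal subset whose points are at mutual intrinsic distances at least $t$.
\item $C$ and $c$ are positive constants that may change from line to line. They are absolute unless a dependence is indicated.
\end{itemize}

\begin{definition}
The {\em curvature scale} at $p\in M$ is
\[
\rho(p)=\sup\{t\leq b(p)\mid |A|\leq10^{-3}/t\text{ on }B(p,t)\}.
\]
\end{definition}

The function $\rho$ is 1-Lipschitz, it is positive off $\partial M$, and $H\rho\leq10^{-3}$. If $\rho(p)\geq t$, then $B(p,t)$ contains a graph over the disk of radius $t/2$ in $T_pM$, with gradient at most $10^{-3}$ and Hessian at most $1/t$. This graph contains $B(p,t/2)$. In particular:
\begin{equation}\label{flat}
\text{if $p\in\B(z,t)$ and $\rho(p)\geq10t$, then the component of $M\cap\B(z,t)$ through $p$ lies in $B(p,3t)$.}
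\end{equation}

We also need the intrinsic monotonicity formula. Let $U\subset M\cap\overline\B(z,s)$ be compact and put $a(t)=|N_t(U)|$. Testing the identity $\mathrm{div}_M(X-z)^\top=2+2H\langle X-z,\nu\rangle$ against functions of $d(\cdot,U)$ gives $2a\leq(t+s)(a'+2Ha)$ in the sense of distributions. Hence
\begin{equation}\label{mono}
e^{2Ht}(t+s)^{-2}|N_t(U)|\quad\text{is nondecreasing while $N_t(U)\cap\partial M=\emptyset$.}
\end{equation}
In particular, $|B(p,t)|\geq\pi t^2e^{-2Ht}$ for $t\leq b(p)$.

The next lemma is the only place in the proof of Theorem~\ref{area} where the genus is used.

\begin{lemma}\label{curved}
Let $H\leq1$ and let $U\subset M$ be a compact set on which $b>4$. Then for $t\leq1/10$,
\[
|\{p\in U\mid\rho(p)\leq t\}|\leq Ct^2\big(g+|N_4(U)|\big).
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{GB}
\int_{N_1(U)}|A|^2\leq C\big(g+|N_4(U)|\big).
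\end{equation}
Choose a compact smooth domain $W$ with $N_2(U)\subset W\subset N_3(U)$. For $0<\tau\leq1$, the set $W_\tau=\{p\in W\mid d(p,\partial W)\geq\tau\}$ contains $N_1(U)$. We use the Fiala--Hartman theorem on parallel curves (\cite{Ha}, \cite[Section~4.4]{SST}). It states that for almost every $\tau$ the set $W_\tau$ is bounded by finitely many disjoint piecewise smooth simple closed curves, and that for almost every $\tau_1<1$,
\[
\int_{\tau_1}^1\Big(2\pi\chi(W_\tau)-\int_{W_\tau}K_M\Big)d\tau\leq\mathrm{Length}(\partial W_{\tau_1}).
\]
By the coarea formula we can take $\tau_1<1/2$ with this length at most $C|W|$. So for some $\tau\in(\tau_1,1)$, where we may assume $\tau_1>1/4$,
\[
-\int_{W_\tau}K_M\leq C|W|-2\pi\chi(W_\tau).
\]
Suppose that $W_\tau$ has $k$ components and $n$ boundary curves, and that $k'$ components of $M-W_\tau$ are adjacent to it. Each of the latter contains a ball $B(y,\tau)$ with $y\in\partial W$, so $k'\leq C|N_4(U)|$. Form the graph whose vertices are these $k+k'$ components and whose edges are the $n$ curves. Its first Betti number is at most $g$, so $n\leq g+k+k'$. Therefore $-\chi(W_\tau)\leq2g+n-2k\leq3g+k'$, and \eqref{GB} follows from the Gauss equation.

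Next let $Y$ be a $2t$-net of $\{y\in N_{2t}(U)\mid |A|(y)\geq10^{-3}/(2t)\}$. The set to be estimated lies in $N_{4t}(Y)\subset N_1(U)$. The balls $B(y,t)$, $y\in Y$, are disjoint, and $\int|A|^2\geq c$ on each of them. This is the usual argument of~\cite{CS}: if $x$ maximizes $(t-d(x,y))|A|(x)$, then $|A|\leq2|A|(x)$ on $B(x,c/|A|(x))$, and since $H\leq|A|(x)$, interior estimates give $|A|\geq|A|(x)/2$ on a ball of comparable radius. Thus $\#Y\leq C\int_{N_1(U)}|A|^2$.

Finally, use polar coordinates about the nearest point of $Y$. Along a minimizing geodesic from $Y$, the area element $J$ satisfies $J''=-K_MJ\leq\frac12|A|^2J$. So $J(u)\leq u\big(1+\frac12\int|A|^2J\big)$, where the integral is over the geodesic. Integrating,
\[
|N_{4t}(Y)|\leq16\pi t^2\,\#Y+4t^2\int_{N_{4t}(Y)}|A|^2 .
\]
The lemma now follows from \eqref{GB}.
\end{proof}

An oriented immersed surface of constant mean curvature is {\em stable} if $\int|A|^2f^2\leq\int|\nabla f|^2$ for all $f$ with compact support in its interior. A surface with a positive Jacobi function is stable~\cite{FS}. We use three facts about stable surfaces in $\rth$.
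\begin{itemize}
\item[(S1)] If $H>0$, every point is at distance at most $\pi/(2H)$ from the boundary (Mazet~\cite{Ma}).
\item[(S2)] A complete one without boundary is a plane (by (S1) and~\cite{FS}).
\item[(S3)] $|A|(p)\leq C/d(p,\partial)$, with $C$ independent of $H$ (see~\cite{RST}).
\end{itemize}

\begin{lemma}\label{minima}
\begin{enumerate}
\item There is an absolute constant $S\geq1$ with the following property. For $t>0$ let
\[
L_t=\{p\in M\mid\rho(p)\leq2t\text{ and }\rho>t\text{ on }B(p,St)\}.
\]
Then any $(t/100)$-net of $L_t\cap\B(z,t)$ has at most $C$ points.
\item If $H=1$, $R>\pi/2$ and $t>0$, then any $(t/100)$-net of $\{p\in\B(z,1)\mid\rho>t\text{ on }B(p,R)\}$ has at most $C_{R,t}$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
In item~1, rescale so that $t=1$. Suppose that either item fails along a sequence $M_n$, with $S=S_n\to\infty$ in the first case. Then the nets contain points $p_n,q_n$ with $d(p_n,q_n)\geq t/100$ and $|p_n-q_n|+|\nu(p_n)-\nu(q_n)|\to0$. After translating and passing to a subsequence, the balls of radius $S_n$ (or $R$) about $p_n$ and about $q_n$ converge smoothly to pointed immersed surfaces of the same constant mean curvature. Small graphs about $p_n$ and $q_n$ are disjoint, and their limits are tangent with the same normal. By the maximum principle and unique continuation, the two limits are locally the same surface.

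Hence, on any compact connected domain in the universal cover of the first limit that contains the base point, the sheet through $q_n$ is the normal graph of a function $u_n\to0$ over the sheet through $p_n$. Since $M_n$ is embedded, the zero set of $u_n$ is open. It is therefore empty. By Harnack's inequality, the normalized functions $|u_n|$ subconverge to a positive Jacobi function, so the cover is stable. In item~2 this contradicts (S1). In item~1 the limit is a plane by (S2), which contradicts $\rho(p_n)\leq2$.
\end{proof}

Say that interior points $p,q$ are {\em one step} apart if $d(p,q)\leq\frac1{10}\min\{\rho(p),\rho(q),1\}$. Put $\bar\rho=\min\{\rho,1\}$. The points one step from a ball $B(x,\bar\rho(x)/100)$ lie in the almost flat disk $B(x,\bar\rho(x)/8)$, so they are covered by $C$ balls of the same form. By induction,
\begin{equation}\label{steps}
\text{the set of points within $j$ steps of a given point has area at most $C^j$.}
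\end{equation}

\begin{lemma}\label{descent}
Let $\tau\leq1\leq\lambda$ be powers of two and suppose $\tau<\rho(p)\leq\lambda$. There is a path from $p$ of length at most $S\lambda$, along which $\rho\geq\tau$, that ends either at a point where $\rho=\tau$ or at a point of $L_t$ for some power of two $t\in[\tau,\lambda)$. All of its points are within $C_\lambda\log(2/\tau)$ steps of $p$.
\end{lemma}

\begin{proof}
Let $t$ be the power of two with $t<\rho(p)\leq2t$. If $p\in L_t$, stop. Otherwise follow a shortest path to the set $\{\rho\leq t\}$. It has length at most $St$, we have $\rho\geq t$ along it, and $\rho=t$ at its end point. It takes at most $C_\lambda$ steps. If $t>\tau$, repeat from the end point with $t/2$ in place of $t$.
\end{proof}

The quantity that we will estimate is
\[
m(\ell,t)=\sup_{z\in\rth}\big|\{p\in M\cap\B(z,t)\mid b(p)\geq\ell,\ \rho(p)\leq t\}\big|.
\]

\begin{lemma}\label{doubling}
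If $\lambda\geq1$ is a power of two, then $m(\ell+2S\lambda,\lambda)\leq C_\lambda\big(m(\ell,\frac12)+1\big)$.
\end{lemma}

\begin{proof}
Consider the points of $\B(z,\lambda)$ with $b\geq\ell+2S\lambda$ and $\rho\leq\lambda$. Those with $\rho\leq\frac12$ have area at most $C_\lambda m(\ell,\frac12)$. To the others apply Lemma~\ref{descent} with $\tau=\frac14$. The paths end in $\B(z,(S+1)\lambda)$, at points where $b\geq\ell+1$. Take a $\frac1{100}$-net of the end points with $\rho=\frac14$. The balls of radius $\frac1{200}$ about its points are disjoint and lie in $\{\rho\leq\frac12,\ b\geq\ell\}$, so the net has at most $C_\lambda m(\ell,\frac12)$ points. By Lemma~\ref{minima}, the remaining end points are within $C_\lambda$ steps of a set of $C_\lambda$ points. Now apply \eqref{steps}.
\end{proof}

\section{Stacks of Graphs.}\label{sec:stacks}

Let $V\subset M$, and let $\sigma$ be a 1-Lipschitz function on $M$ with $0\leq\sigma\leq\rho$. The absolute constant $\eta\in(0,\frac1{100})$ in the next definition is fixed in Proposition~\ref{regular}.

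\begin{definition}
A point $p$ is the {\em center of an $s$-stack} for $(V,\sigma)$ if, in some orthonormal coordinates with origin $p$, there are functions $u_-<u_0<u_+$ on $D(4s)$ with $u_0(0)=0$ such that:
\begin{enumerate}
\item their gradients are at most $\frac1{10}$ and their graphs lie in $V\cap\{\sigma>0\}$;
\item $u_+-u_-\leq\eta s$;
\item no point of $V$ lies between the graphs of $u_-$ and $u_+$, other than those of the graph of $u_0$.
\end{enumerate}
The {\em core} of the stack is the graph of $u_0$ over $D(s)$. It contains $B(p,s)$ and lies in $B(p,2s)$. The stack is {\em coherent} if $\langle\nu,e_3\rangle$ has the same sign on all three graphs.
\end{definition}

We first show that when the area is large, most points are centers of coherent stacks.

\begin{lemma}\label{count}
Let $H\leq1$, $R\geq1$ and $s\leq10^{-6}$. Assume that $b>1$ on $V$, and that $B(x,10^4s)\subset V$ whenever $x\in V\cap\B(z,R+1)$ and $\sigma(x)\geq10^4s$. Put
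\[
Z=|\{q\in N_s(V)\cap\B(z,R+1)\mid\sigma(q)\leq2\cdot10^4s\}|.
\]
\begin{enumerate}
\item Outside a set of area $C(Z+R^3/s)$, every point of $V\cap\B(z,R)$ is the center of an $s$-stack.
\item Outside a set of area $C(Z+R^3/(Hs^2))$, every such point is the center of a coherent $s$-stack.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $\B(z,R)$ by $C(R/s)^3$ balls $\B(y,s)$ with $y\in\B(z,R)$, such that the balls $\B(y,30s)$ have bounded overlap. Fix one of them.

Each $x\in V\cap\B(y,20s)$ with $\sigma(x)\geq10^4s$ lies on a graph in $V\cap\{\sigma>0\}$ over a disk of radius $5000s$ in $T_xM$, with gradient at most $10^{-3}$. Two such tangent planes make an angle of at most $\frac1{20}$, since otherwise the graphs would cross. So in suitable coordinates centered at $y$, all these points lie on graphs over $D(100s)$ with gradient at most $\frac1{10}$, Hessian at most $1/s$ and height at most $40s$. As $M$ is embedded and compact, these graphs form a finite ordered family $v_1<\dots<v_k$. Let $G_j$ be the open region between $v_j$ and $v_{j+1}$ over $D(6s)$. The total volume of the $G_j$ is at most $Cs^3$.

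Call $G_j$ {\em thick} if $v_{j+1}-v_j>\eta s/2$ somewhere on $D(5s)$. It then has volume at least $cs^3$, so at most $C$ of the regions are thick.

Call $G_j$ {\em occupied} if it is not thick, one of its two graphs meets $\B(y,s)$, and it contains a point $x\in V$ lying over $D(5s)$. Then $x\in\B(y,20s)$ and $x$ lies on none of the graphs, so $\sigma(x)<10^4s$. The ball $B(x,s/2)$ cannot meet the graphs, because they are open subsets of $M$ that extend over $D(100s)$. So it lies in $G_j$. It has area at least $cs^2$ and it is part of the set defining $Z$. Hence, summed over all $y$, the number of occupied regions is at most $CZ/s^2$.

Let $p\in V\cap\B(y,s)$ satisfy $\sigma(p)\geq10^4s$; the points of $V\cap\B(z,R)$ with smaller $\sigma$ have area at most $Z$. Then $p$ lies on some $v_j$. It is the center of an $s$-stack unless $j\in\{1,k\}$ or one of $G_{j-1},G_j$ is thick or occupied. Each graph has area at most $Cs^2$ in $\B(y,s)$, so summing over $y$ gives item~1.

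Suppose now that $\langle\nu,e_3\rangle$ has opposite signs on $v_j$ and $v_{j+1}$. Subtracting their mean curvature equations shows that $w=v_{j+1}-v_j>0$ satisfies $\mathrm{div}(a\nabla w)=\pm4H$, where $a$ is a symmetric matrix with $|a|+s|\nabla a|\leq C$. Testing with a standard cutoff function $\zeta$ supported in $D(6s)$ gives
\[
cHs^2\leq\Big|\int w\,\mathrm{div}(a\nabla\zeta)\Big|\leq Cs^{-2}\,\mathrm{Vol}(G_j).
\]
So there are at most $C/(Hs)$ such indices $j$ for each $y$. They account for a total area of at most $CR^3/(Hs^2)$, which proves item~2.
\end{proof}

Our next goal is to show that the middle sheet of a coherent stack is regular on a scale that may be far larger than the stack. This needs two lemmas.

A connected $H$-surface $\Sigma$ without boundary that is properly embedded in an open ball $\B$ separates it into two components. The one into which $\nu$ points is the {\em mean convex side} of $\Sigma$.

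\begin{lemma}\label{barrier}
Let $\Sigma,\Sigma'$ be distinct components of $M\cap\B$, disjoint from $\partial M$, whose mean convex sides satisfy $\Omega'\subset\Omega$. There is an open set $E$ with $\Omega'\subset E\subset\Omega$ whose boundary in $\B$ is a smooth stable $H$-surface, with mean curvature vector pointing into $E$. Each component of this boundary is equal to $\Sigma$, equal to $\Sigma'$, or disjoint from both.
\end{lemma}

\begin{proof}
Let $E$ minimize $\mathcal F(E)=\mathrm{Per}(E;\B)-2H\,\mathrm{Vol}(E)$ among sets with $\Omega'\subset E\subset\Omega$. Near a point of $\Sigma$, the translates of $\Sigma$ in the normal direction at that point form a foliation by $H$-graphs. Its unit normal calibrates $\Omega$ for $\mathcal F$. So if $F$ differs from $E$ only near that point, then $\mathcal F(\Omega)\leq\mathcal F(F\cup\Omega)$. Since $\mathcal F(F\cap\Omega)+\mathcal F(F\cup\Omega)\leq\mathcal F(F)+\mathcal F(\Omega)$, we get $\mathcal F(E)\leq\mathcal F(F\cap\Omega)\leq\mathcal F(F)$. The same argument, with unions and intersections exchanged, applies near $\Sigma'$.

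Thus $E$ minimizes $\mathcal F$ locally without constraints, and its boundary is a smooth $H$-surface. The last assertion follows from the maximum principle. Each component can be varied at least to one side within the constraints. This gives stability, since the second variation has the same value on $f$ and on $|f|$.
\end{proof}

\begin{lemma}\label{slab}
There is an $\ve_0>0$ with the following property. Let $\Sigma$ be an $H$-surface without boundary, properly embedded in $D(8)\times\mathbb R$, with $H\leq\ve_0$ and $|x_3|\leq\ve_0$ on $\Sigma$. If the part of $\Sigma$ over $D(1)$ is a single graph with gradient at most $1$, then the part over $D(2)$ is a single graph with gradient at most $1$ and $|A|\leq1$.
\end{lemma}

\begin{proof}
Write $x=(x_1,x_2)$, let $\nu'$ be the horizontal part of $\nu$, and put
\[
v=e^{-2|x|^2}-e^{-98}+ax_3^2 .
\]
The planar Laplacian of $e^{-2|x|^2}$ is at least some $c>0$ for $1\leq|x|\leq8$. So in this range
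\[
\Delta_\Sigma v\geq c-C|\nu'|^2+2a|\nu'|^2-CH(1+a\ve_0)\geq c/2,
\]
provided that $a$ is a large absolute constant and $\ve_0$ is small. For small $\ve_0$, the positive part $v^+$ has compact support in $\Sigma$, and $v\geq c$ over $D(6)$. From $0=\int\Delta_\Sigma(v^+)^2\geq2\int v^+\Delta_\Sigma v$ we conclude that the area of $\Sigma$ over $D(6)$ is at most $C$ times its area over $D(1)$. It is therefore bounded by an absolute constant.

Now take a sequence of such surfaces with $\ve_0\to0$. Over $D(6)$, a subsequence converges to a stationary varifold supported in $\{x_3=0\}$. By the constancy theorem its multiplicity is constant, and it equals one over $D(1)$. By Allard's theorem the surfaces are eventually single graphs over $D(3)$, and they converge smoothly to the plane (see~\cite{Si} for both theorems). This proves the lemma.
\end{proof}

\begin{proposition}\label{regular}
There are absolute constants $\eta,c_0>0$ such that the following holds. Let $Hr\leq1$ and $\delta\leq c_0r$, and let $p$ be the center of a coherent $\delta$-stack. Let $p_\pm=(0,0,u_\pm(0))$. Suppose that the components of $M\cap\B(p,r)$ through $p_-$, $p$ and $p_+$ are contained in $V-\partial M$. Then $\rho(p)\geq c_0r$.
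\end{proposition}

\begin{proof}
Call these components $\Sigma_-,\Sigma_0,\Sigma_+$, and call their mean convex sides $\Omega_-,\Omega_0,\Omega_+$. We may assume that $\nu$ points upward on the three graphs. The open segment from $p$ to $p_+$ misses $V$. It leaves $p$ into $\Omega_0$ and reaches $p_+$ from outside $\Omega_+$. Hence $\Sigma_+\neq\Sigma_0$, the surface $\Sigma_+$ lies in $\Omega_0$, and $\Sigma_0$ misses $\overline{\Omega}_+$. It follows that $\Omega_+\subset\Omega_0$. In the same way $\Sigma_-\neq\Sigma_0$ and $\Omega_0\subset\Omega_-$. Lemma~\ref{barrier} gives sets
\[
\Omega_+\subset E_+\subset\Omega_0\subset E_-\subset\Omega_-.
\]
By (S3), their boundaries satisfy $|A|\leq C/r$ in $\B(p,r/2)$. If one of them contains $\Sigma_0$ we are done, so assume that both are disjoint from $\Sigma_0$.

Let $q_+$ be the lowest point of $\overline E_+$ on the segment $[p,p_+]$, and let $q_-$ be the lowest point of $\overline E_-$ on $[p_-,p]$. The surfaces $\partial E_\pm$ do not cross the graphs of the stack. So, if $\eta$ and $c_0$ are small, their slopes at $q_\pm$ are at most $\frac15$. Hence they contain graphs $w_\pm$ through $q_\pm$ over a disk $D(c_1r)$, with gradient at most $\frac14$, and
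\[
u_-\leq w_-<u_0<w_+\leq u_+\quad\text{on }D(4\delta).
\]
The two graphs are disjoint, since they lie on different sides of $\Sigma_0$. By the choice of $q_\pm$, both have upward mean curvature vector. Thus $w_+-w_-$ is a positive solution of a homogeneous uniformly elliptic equation. Harnack's inequality gives $w_+-w_-\leq C\eta\delta$ on $D(c_1r/2)$.

Let $\Sigma_*$ be the part of $\Sigma_0$ between these two graphs over $D(c_1r/2)$. Over $D(4\delta)$ it is exactly the graph of $u_0$, because $\Sigma_0\subset V$. Rotate the coordinates about $p$ so that the tangent plane of $\partial E_-$ at $q_-$ becomes horizontal. Then $\Sigma_*$ is properly embedded in $D(c_1r/4)\times\mathbb R$, it satisfies
\[
|x_3|\leq C(\eta\delta+|x|^2/r),
\]
and over $D(\delta)$ it is a single graph with gradient at most $1$. For $\delta\leq t\leq c_2r$, its part over $D(8t)$ satisfies $|x_3|\leq C(\eta+c_2)t$, and $Ht\leq c_2$. Fix $\eta$ and $c_2$ so small that Lemma~\ref{slab} applies after scaling by $1/t$. Apply it successively with $t=\delta,2\delta,4\delta,\dots$. We find $t\geq c_2r/2$ such that $\Sigma_*$ is a graph over $D(2t)$ with $|A|\leq1/t$. Therefore $\rho(p)\geq10^{-3}c_2r/2$, and the proposition holds for small $c_0$.
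\end{proof}

\section{The Area Estimates.}\label{sec:area}

Theorem~\ref{area} will follow by iterating the next proposition. It says that if the non-flat part of $M$ has large area at one scale, then the same is true at half that scale, somewhat closer to the boundary.

\begin{proposition}\label{main}
There are absolute constants $\Lambda\geq1$ and $\theta\in(0,\frac1{10})$, and for each $g$ a number $H_g>0$, such that the following holds. Suppose that $H\leq H_g$, and let $\ell\geq T:=H^{\theta-1}$. If $m(\ell,1)>\Lambda/H$, then $m(\ell-T,\frac12)>\Lambda/H$.
\end{proposition}

\begin{proof}
Put
\[
\cA=\Lambda/H,\qquad r=H^{2\theta},\qquad\delta=H^{1/4},
\]
and suppose that $m(\ell,1)>\cA\geq m(\ell-T,\frac12)$. We choose $\Lambda$ in Step~3 and $\theta$ in Step~4. The constants $C$ and $c$ do not depend on $\Lambda$, $\theta$ or $g$. Throughout, $H$ is small in terms of these three numbers, and $o(\cdot)$ refers to $H\to0$.

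\medskip\noindent{\em Step 1: components in balls of radius $2r$.}
Let $\omega=C_1r\cA$, where $C_1$ is a large absolute constant. Note that $\omega\to\infty$ and $\omega=o(T)$. We claim:
\begin{equation}\label{local}
\text{if $b(y)\geq\ell-T/2$, then the component of $M\cap\B(y,2r)$ through $y$ lies in $B(y,\omega)$.}
\end{equation}
Otherwise the component contains a path $\beta$ from $y$, which we stop when it first reaches distance $\omega$ from $y$. By \eqref{flat}, $\rho\leq20r$ on $\beta$. So $N_{1/4}(\beta)$ lies in $\B(y,\frac12)\cap\{\rho\leq\frac12,\ b\geq\ell-T\}$, and its area is at most $\cA$. On the other hand, $N_r(\beta)$ contains $c\omega/r$ disjoint balls of radius $r$, so its area is at least $c\omega r$. By \eqref{mono}, $|N_{1/4}(\beta)|\geq c\omega/r=cC_1\cA$. This is a contradiction if $C_1$ is large.

\medskip\noindent{\em Step 2: the set $V$.}
Choose $z$ so that
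\[
P=\{p\in M\cap\B(z,1)\mid b(p)\geq\ell,\ \rho(p)\leq1\}
\]
has area greater than $\cA$. Let $R=S+3$, and let $\lambda$ be the least power of two exceeding $10R+30$. By Lemma~\ref{doubling}, the set
\[
F=\{p\in M\cap\B(z,\lambda)\mid b(p)\geq\ell-T/2,\ \rho(p)\leq\lambda\}
\]
has area at most $C\cA$. By averaging, there is $\ell_1\in[\ell-T/3,\ell-T/6]$ such that, with $\ell_2=\ell_1+\omega$,
\begin{align}
|F\cap\{\ell_1-1\leq b\leq\ell_2+1\}|&\leq C\cA\omega/T=o(\cA),\label{wide}\\
|F\cap\{\min_{i=1,2}|b-\ell_i|\leq2\cdot10^4\delta\}|&\leq C\cA\delta/T.\label{narrow}
\end{align}
Note that $\ell_2\leq\ell-T/7$.

Let $V$ be the set of points with $b\geq\ell_1$ that lie in a component of $M\cap\B(z,R+2)$ meeting $P$. Then $P\subset V$. By \eqref{flat}, $\rho<10(R+2)$ on $V$, and so $N_5(V)\subset F$. Since $g\leq\cA$, Lemma~\ref{curved} gives
\begin{equation}\label{few}
|\{p\in N_1(V)\mid\rho(p)\leq t\}|\leq Ct^2\cA\qquad\text{for }t\leq\tfrac1{10}.
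\end{equation}

\medskip\noindent{\em Step 3: stacks at two scales.}
Apply item~2 of Lemma~\ref{count} with $\sigma=\min\{\rho,(b-\ell_2)^+\}$ and $s\leq10^{-6}$. By \eqref{wide} and \eqref{few}, the points of $P$ that are not centers of coherent $s$-stacks have area at most
\[
C\Big(s^2+\frac1{\Lambda s^2}\Big)\cA+o(\cA).
\]
Fix first $s$ and then $\Lambda$ so that this is at most $\cA/2$. We call these stacks {\em coarse}.

Next apply item~1 of Lemma~\ref{count} at the scale $\delta$, with $\sigma=\min\{\rho,|b-\ell_1|,|b-\ell_2|\}$. We call these stacks {\em fine}. By \eqref{narrow} and \eqref{few}, every point of $V\cap\B(z,R)$ is the center of a fine stack, apart from a set $\mathcal E$ with
\begin{equation}\label{fine}
|\mathcal E|\leq C(\delta^2\cA+\delta\cA/T+1/\delta)\leq C\delta^2\cA.
\end{equation}

Let $x$ lie in the core of a stack of either kind, and let $x_\pm$ be the first points of $V$ on the rays $x\pm t\nu(x)$, $t>0$. They lie on the two outer graphs of the stack. Call $x$ {\em favorable} if
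\[
\langle\nu(x_\pm),\nu(x)\rangle>0\quad\text{and}\quad b(x_\pm)>\ell_2\qquad\text{for both signs.}
\]
This condition depends only on $x$ and $V$, not on the stack. Since $b\neq\ell_2$ on the graphs of a stack, either all points of a given core are favorable or none is. The core of a coherent coarse stack is favorable.

\medskip\noindent{\em Step 4: a path from a coarse stack to a point of high curvature.}
Let $\tau$ be the power of two with $c_0r/4<\tau\leq c_0r/2$. Then $\delta=o(\tau)$. Let
\[
Q=\{x\in V\cap\B(z,R-1)\mid\rho(x)\geq\tau,\ b(x)\geq\ell_2+1\}.
\]
For $x\in Q$ we have $B(x,\tau/4)\subset V\cap\B(z,R)$. Call $x\in Q$ {\em bad} if
\[
|\mathcal E\cap B(x,\tau/4)|>10^{-4}\delta\tau.
\]
Take a $(\tau/100)$-net of the bad points. The balls of radius $\tau/4$ about its points have bounded overlap, because $\rho\geq\tau$ at their centers. By \eqref{fine}, the net has at most $C\delta\cA/\tau$ points. Add to it a $(t/100)$-net of $L_t\cap\B(z,R)$ for each power of two $t\in[\tau,1)$. By Lemma~\ref{minima} this adds at most $C\tau^{-3}$ points. Every bad point, and every point of these sets $L_t\cap\B(z,R)$, is one step from the resulting finite set.

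By \eqref{steps}, the points within $C\log(2/\tau)$ steps of this finite set have area at most
\[
\tau^{-C_2}(\delta\cA+1),
\]
where $C_2$ is absolute. Fix $\theta$ so that $2\theta C_2<\frac14$. This area is then $o(\cA)$. By \eqref{few}, the area of $P\cap\{\rho\leq\tau\}$ is also $o(\cA)$.

Since $|P|>\cA$, there is a point $p\in P$ outside both of these sets that is the center of a coherent coarse stack. Let $\gamma$ be the path from $p$ given by Lemma~\ref{descent}, with upper scale $1$. It has length at most $S$, so it lies in $Q$. By the choice of $p$, it contains no bad point and does not end in any $L_t$. Hence it ends at a point $q$ with $\rho(q)=\tau$.

\medskip\noindent{\em Step 5: the contradiction.}
For $x\in\gamma$, let $\Pi_x\subset B(x,\tau/4)$ be the graph over an open square of side $\tau/4$ centered at $x$ in $T_xM$. Consider the curves in $\Pi_x$ lying over the maximal segments parallel to a side of the square. Call such a curve {\em full} if it is covered by cores of fine stacks.

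If a point lies in no such core, then no point within distance $\delta$ of it is a center. So a curve that is not full meets $\mathcal E$ over a set of length at least $\delta/2$. Since $x$ is not bad, Fubini's theorem shows that in each of the two directions, the curves that are not full are indexed by a set of measure at most $2\cdot10^{-4}\tau$. Let $\Gamma_x$ be the union of the full curves. It is connected, because there are full curves in both directions, and
\[
|\Pi_x-\Gamma_x|\leq10^{-4}\tau^2.
\]
As $\Gamma_x$ is covered by cores, which are open in $M$, either all of its points are favorable or none is.

If $x,x'\in\gamma$ and $d(x,x')\leq\tau/100$, then $\Pi_x$ and $\Pi_{x'}$ both contain $B(x,\tau/10)$, which has area at least $10^{-2}\tau^2$. So $\Gamma_x$ meets $\Gamma_{x'}$. The set $\Gamma_p$ is favorable, since it lies in the core of the coarse stack centered at $p$. Moving along $\gamma$, we conclude that $\Gamma_q$ is favorable.

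Choose a point of $\Gamma_q\cap B(q,\tau/10)$ and a fine stack whose core contains it. This stack is coherent, and its center $p^*$ satisfies
\[
\rho(p^*)\leq\tau+\tau/10+2\delta<c_0r.
\]
The three points of the stack on its axis belong to $V$ and satisfy $b>\ell_2$. By \eqref{local}, the components of $M\cap\B(p^*,r)$ through them lie in $\{b>\ell_1\}$. They also lie in $\B(z,R+2)$, so they are contained in $V$. Proposition~\ref{regular} now gives $\rho(p^*)\geq c_0r$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{area}.]
Scale so that $H=1$, and assume $\ve\leq1$. Put $\ell_0=\ve/4$. Choose $t_0\leq\min\{H_g,\ve/100\}$ so small that the numbers $t_j=2^{-j}t_0$ satisfy $\sum_jt_j^\theta<\ell_0/2$, and put $\ell_{j+1}=\ell_j-t_j^\theta$. The surface $t_j^{-1}M$ has mean curvature $t_j$. Applied to it, Proposition~\ref{main} says that
\[
m(\ell_j,t_j)>\Lambda t_j\quad\Longrightarrow\quad m(\ell_{j+1},t_{j+1})>\Lambda t_j>\Lambda t_{j+1}.
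\]
But $\rho$ has a positive minimum on the compact set $\{b\geq\ell_0/2\}$, so $m(\ell_j,t_j)=0$ for large $j$. Therefore
\begin{equation}\label{small}
m(\ve/4,t_0)\leq\Lambda t_0 .
\end{equation}

Let $R=\pi/2+\ve/2$, and consider the points $p\in\B(z,1)$ with $b(p)\geq\pi/2+\ve$. Those with $\rho(p)\leq t_0$ have area at most $C_{g,\ve}$ by \eqref{small}. So do those for which $\rho>t_0/2$ on $B(p,R)$, by item~2 of Lemma~\ref{minima}.

From any remaining point $p$, a shortest path to $\{\rho\leq t_0/2\}$ has length at most $R$. So $p$ is within $C/t_0$ steps of a point $q\in\B(z,4)$ with $\rho(q)=t_0/2$ and $b(q)\geq\ve/2$. The ball $B(q,t_0/200)$ lies in $\{\rho\leq t_0,\ b\geq\ve/4\}$. By \eqref{small}, a $(t_0/100)$-net of these points $q$ has at most $C_{g,\ve}$ elements. The theorem follows from \eqref{steps}.
\end{proof}

\section{Properness and Area Growth of $H$-surfaces with Finite Genus.}\label{sec:proper}

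In this section $M$ is complete, and we scale so that $H=1$.

\begin{proof}[Proof of Theorem~\ref{proper} and Corollary~\ref{iff}.]
Suppose that $\partial M$ is compact and that $M\cap\B(z,4)$ has genus at most $g$. Let $U$ be a compact subset of $(M\cap\B(z,1))-N_4(\partial M)$. By completeness there is a compact subsurface $M'$ with $N_2(U)\subset M'\subset N_3(U)$. It has genus at most $g$, and $U$ is at distance at least $2>\pi/2$ from $\partial M'$. Theorem~\ref{area} bounds $|U|$ by a constant $C_g$. Hence
\[
|M\cap\B(z,1)|\leq C_g+|N_4(\partial M)|,
\]
and the last term is finite because $N_4(\partial M)$ is compact. If $M$ has finite genus, this bound is uniform in $z$. Covering a ball of radius $R$ by $CR^3$ unit balls gives the cubic area growth.

Under the hypotheses of either statement, we have shown that $M$ has finite area in every ball. If $M$ were not proper, some divergent sequence in $M$ would be bounded in $\rth$. After passing to a subsequence, the intrinsic unit balls about its points would be disjoint and would miss $\partial M$. Each has area at least $\pi e^{-2}$ by \eqref{mono}, a contradiction. Conversely, a proper surface meets each ball in a relatively compact set, which has finite genus.
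\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}.]
By Theorem~\ref{proper}, $M$ is proper and $a(R)=|M\cap\B(z,R)|$ grows at most cubically. Given $R\geq1$, choose $R'\geq R$ at which $e^{-t}a(t)$ is at least half of its supremum over $t\geq R$. Then
\[
a(R'+10)\leq Ca(R')\qquad\text{and}\qquad a(R)\leq2e^{R-R'}a(R').
\]
Take $V=M\cap\B(z,R'+2)$ and $\sigma=\rho$, inside a compact subsurface that contains $N_{10}(V)$. Since $M$ is connected and proper, it separates $\rth$, with $\nu$ pointing into one of the two sides. So consecutive sheets have opposite normals, and no $s$-stack with $s\leq10^{-6}$ centered in $\B(z,R')$ is coherent. Lemmas~\ref{count} and~\ref{curved} give
\[
a(R')\leq Cs^2\big(g+a(R')\big)+CR'^3/s^2 .
\]
If $s$ is at most a small absolute constant $s_1$, the term $Cs^2a(R')$ can be absorbed on the left. Take $s^2=\min\{s_1^2,\sqrt{R'^3/g}\}$, or $s=s_1$ if $g=0$. This gives $a(R')\leq C(R'^3+\sqrt{gR'^3})$. Since $e^{R-R'}(R'/R)^3\leq C$, the same bound holds with $R$ in place of $R'$. Rescaling proves the theorem.
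\end{proof}

\begin{remark}\label{minimal}
The conjecture in~\cite{MT} also covers minimal surfaces. There it amounts to the embedded Calabi--Yau conjecture for finite genus, which is known for countably many ends~\cite{MPR} and, to our knowledge, is open in general. Our argument does not reach this case. It needs $H>0$ in item~2 of Lemma~\ref{count}, and rescaled helicoids show that no local area estimate holds for embedded minimal disks.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{CS} H.~I. Choi and R.~Schoen. The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature. {\em Invent. Math.} 81, 1985.

\bibitem{CM2} T.~H. Colding and W.~P. Minicozzi II. The space of embedded minimal surfaces of fixed genus in a 3-manifold II; multi-valued graphs in disks. {\em Ann. of Math.} 160, 2004.

\bibitem{CM} T.~H. Colding and W.~P. Minicozzi II. The Calabi--Yau conjectures for embedded surfaces. {\em Ann. of Math.} 167, 2008.

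\bibitem{FS} D.~Fischer-Colbrie and R.~Schoen. The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature. {\em Comm. Pure Appl. Math.} 33, 1980.

\bibitem{Ha} P.~Hartman. Geodesic parallel coordinates in the large. {\em Amer. J. Math.} 86, 1964.

\bibitem{Il} T.~Ilmanen. {\em Lectures on mean curvature flow and related equations.} ICTP, Trieste, 1995.

\bibitem{Ma} L.~Mazet. Optimal length estimates for stable CMC surfaces in 3-space forms. {\em Proc. Amer. Math. Soc.} 137, 2009. arXiv:0809.4612.

\bibitem{Me} W.~H. Meeks III. The topology and geometry of embedded surfaces of constant mean curvature. {\em J. Differential Geom.} 27, 1988.

\bibitem{MPR} W.~H. Meeks III, J.~P\'erez and A.~Ros. The embedded Calabi--Yau conjecture for finite genus. {\em Duke Math. J.} 170, 2021. arXiv:1806.03104.

\bibitem{MTreg} W.~H. Meeks III and G.~Tinaglia. Existence of regular neighborhoods for $H$-surfaces. {\em Illinois J. Math.} 55, 2011.

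\bibitem{MTcurv} W.~H. Meeks III and G.~Tinaglia. Curvature estimates for constant mean curvature surfaces. arXiv:1502.06110.

\bibitem{MT} W.~H. Meeks III and G.~Tinaglia. The geometry of constant mean curvature surfaces in $\mathbb R^3$. arXiv:1609.08032.

\bibitem{MTtori} W.~H. Meeks III and G.~Tinaglia. Triply periodic constant mean curvature surfaces. arXiv:1611.05706.

\bibitem{Niu} G.~Niu. On do Carmo's question: the properly embedded case. arXiv:2611.08454.

\bibitem{RR} A.~Ros and H.~Rosenberg. Properly embedded surfaces with constant mean curvature. {\em Amer. J. Math.} 132, 2010.

\bibitem{RST} H.~Rosenberg, R.~Souam and E.~Toubiana. General curvature estimates for stable $H$-surfaces in 3-manifolds and applications. {\em J. Differential Geom.} 84, 2010.

\bibitem{SST} K.~Shiohama, T.~Shioya and M.~Tanaka. {\em The geometry of total curvature on complete open surfaces.} Cambridge University Press, 2003.

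\bibitem{Si} L.~Simon. {\em Lectures on geometric measure theory.} Australian National University, 1983.

\bibitem{Wh} B.~White. Controlling area blow-up in minimal or bounded mean curvature varieties. {\em J. Differential Geom.} 102, 2016.

\end{thebibliography}

\end{document}
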